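\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}

\title{Mobility edges of random band matrices in dimensions one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}

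\begin{document}

\begin{abstract}
We study $N\times N$ Hermitian Gaussian block band matrices of band width $W$ on a torus of dimension $d\in\{1,2\}$. Yang and Yin proved lower bounds on the localization lengths throughout the spectrum, and conjectured that these bounds are sharp and locate mobility edges. For $d=1$ we prove this conjecture, up to factors $N^{o(1)}$. An eigenvector of energy $E$ has localization length $\min\{N,W^2(2-|E|)_++W^{6/5}\}$, so for $N^{1/2}\ll W\ll N^{5/6}$ there are mobility edges at distance $N/W^2$ from $\pm2$. For $d=2$ and $W^3\ll N$, we show that the outermost $NW^{-3-\e}$ eigenvectors are localized on the optimal scale $W^{3/2+\e}$, while all but the outermost $NW^{-3+\e}$ are delocalized. The main step for $d=1$ is a rigorous form of the Thouless criterion: a chain of Gaussian cells joined by links of rank $r$ localizes within $(r\log W)^{C}$ cells.
\end{abstract}

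\maketitle
\tableofcontents

\section{Introduction}

A random band matrix (RBM) is a random Hamiltonian on a box with $N=L^d$ sites whose hopping has range $W$. For large $W$ its eigenvalues follow the semicircle law on $[-2,2]$. Its eigenvectors may be localized or delocalized, depending on $W$ and on the energy.

The dependence on $W$ in the bulk is now well understood for $d=1$, where the predicted localization length is $W^2$ \cite{FM}. Delocalization for $W\gg N^{1/2}$ is due to Yau and Yin \cite{YauYin} and was generalized in \cite{ER}. Following the work in \cite{Sch,PSSS,CS,CPSS}, Drogin \cite{D1} proved localization on the scale $W^2$ for a large class of real band matrices. More recent results cover Poisson statistics \cite{FZ}, the critical window \cite{GR}, and the block Anderson model \cite{D2,Yin}. For $d=2$, bulk eigenvectors are delocalized when $W\ge L^\delta$ \cite{DYYY}, and even when $W\ge(\log N)^{1+\e}$ \cite{LY}.

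At the spectral edges, the eigenvalue statistics change at the larger band width $W=L^{1-d/6}$ \cite{Sod,LZ}. Yang and Yin \cite{YY} studied the eigenvectors between the two thresholds. For $W=L^\alpha$, they proved delocalization when $2-|E|\gg N^{-c_{d,\alpha}}$, where $c_{1,\alpha}=2\alpha-1$ and $c_{2,\alpha}=\alpha$. They also proved lower bounds on the localization lengths of the remaining eigenvectors. They conjectured that these bounds are sharp, so that localized and delocalized states coexist in one matrix.

The known localization results do not reach this regime. The bound of \cite{D1} holds near $\pm2$ but does not improve there, so it gives no information once $W\ge N^{1/2}$. The results of \cite{PSSS} in higher dimensions require weak hopping. Mobility edges are known for the Bethe lattice \cite{AL} and for a mean-field block model \cite{FSYY}, but, to our knowledge, not for RBMs.

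In this paper we prove the matching upper bounds at every energy for $d=1$. For $d=2$ we determine, up to a factor $W^\e$, the eigenvalue index at which the transition occurs.

\subsection{The model and overview of main results}

We work with the model of \cite{YY}.

\begin{definition}[Random band matrices]\label{def:model}
Let $d\in\{1,2\}$, let $n\ge3$ and $W$ be odd, and put $L=nW$ and $N=L^d$. Partition the torus $\Z_L^d$ into cubes of side $W$, called blocks and indexed by $a\in\Z_n^d$. Fix $s_0,s_1>0$ with $s_0+2ds_1=1$. The Hermitian matrix $H=(H_{xy})_{x,y\in\Z_L^d}$ has centered Gaussian entries, independent up to symmetry, real on the diagonal and circularly symmetric complex off it. The variance $\E|H_{xy}|^2$ is $s_0W^{-d}$ if $x,y$ lie in the same block, $s_1W^{-d}$ if they lie in neighboring blocks, and zero otherwise.
\end{definition}

Our results, stated precisely in Section \ref{sec:main}, are as follows.
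\begin{itemize}
\item \textbf{Localization for $d=1$} (Theorem \ref{thm:loc}). In every volume, the Green's function and the eigenfunction correlator decay exponentially on the scale $W^\e(W^2(2-|E|)_++W^{6/5})$.
\item \textbf{Mobility edges for $d=1$} (Theorem \ref{thm:1d}). The localization length and the sup-norm of every eigenvector are determined up to $N^{o(1)}$.
\item \textbf{Mobility edges for $d=2$} (Theorem \ref{thm:2d}). The transition occurs at the index $NW^{-3+o(1)}$, counted from either edge.
\end{itemize}

\subsection{Difficulties and new ideas}

Schenker's method \cite{Sch} derives decay of the Green's function from fluctuations of its logarithm. In \cite{D1}, each block contributes a variance of order $1/W$, whatever the energy. At the edge we need the equivalent of a variance $W^{-1/5}$ per block. The local laws of \cite{YY} detect this scale, but they do not apply at real energies.

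We connect the two through the number of channels, as suggested by the criterion of Thouless \cite{Th}. The local law shows that the transmission through a segment slightly longer than the conjectured length has rank $r\le W^\e$, up to a negligible error. We then show that two adjacent blocks, placed between links of rank $r$, make the logarithm of the transmission fluctuate by $(r\log W)^{-C}$. This estimate is uniform in the self-energies produced by the rest of the system, so it needs no knowledge of the density of states at real energies. It uses Gaussian integration by parts along a vector field that dilates the transmission and fixes the outgoing Schur complement.

Several ingredients have precedents. Perturbations of Mermin--Wagner type were brought to RBMs in \cite{CPSS}, and the Schur complements are held fixed in \cite{D1}. Malliavin-type arguments appear in \cite{D2} and in \cite{Yin}, where a variation is matched on a few strongly amplified directions. Local laws on smaller auxiliary tori are used in \cite{FZ,Yin}. Our Bernoulli decomposition is in the spirit of \cite{AGKW}.

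For $d=2$, the usual proof of band edge localization starts from a Lifshitz tail estimate \cite{AW}. We replace it by a comparison related to the Harris criterion \cite{Ha}. In the natural edge units, and up to small powers of $W$, the top eigenvalue of a square of side $t$ fluctuates by at least $t^{-1}$. Cutting the system into such squares costs only $t^{-2}$. Hence the upper quantiles of that eigenvalue already lie in the localized phase, although we do not compute them.

\subsection*{Organization of the remaining text}
Section \ref{sec:main} states the results and Section \ref{sec:tools} collects the tools. Section \ref{sec:chain} treats chains with links of low rank. Sections \ref{sec:1d} and \ref{sec:2d} contain the proofs for $d=1$ and $d=2$.

The letters $x,y$ denote sites and $a,b$ denote blocks, and $|x-y|$, $|a-b|$ are periodic graph distances. For a set $\Lambda$ of blocks, $P_\Lambda$ is the coordinate projection and $H^\Lambda$ is the restriction of $H$. We write $A_{ab}=P_aAP_b$, $v_a=P_av$, $G(z)=(H-z)^{-1}$ and $G^\Lambda(z)=(H^\Lambda-z)^{-1}$, the last extended by zero. The operator norm is $\|\cdot\|$ and the Hilbert--Schmidt norm is $\|\cdot\|_2$.

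Constants $c,C$ do not depend on $W$ or $n$, and $W$ is always large. An event holds \emph{with high probability} (w.h.p.) if, for each fixed $D$, its probability is at least $1-W^{-D}$ for large $W$. A quantity is \emph{negligible} if, for each fixed $D$, its norm is at most $W^{-D}$ w.h.p. Such statements are uniform in their parameters, so polynomially many of them can be combined.

\section{Main results}\label{sec:main}

Let $\lambda_1<\dots<\lambda_N$ be the eigenvalues of $H$, which are almost surely simple, and let $u_1,\dots,u_N$ be unit eigenvectors. Put $\kappa_E=|2-|E||$. For $d=1$, the relevant length, measured in blocks, is
\[
\xi(E):=\begin{cases}W(\kappa_E+W^{-4/5}),&|E|\le2,\\ (\kappa_E+W^{-4/5})^{-1/4},&|E|>2.\end{cases}
\]

\begin{theorem}[Localization]\label{thm:loc}
Let $d=1$ and fix $\e,C_0>0$. For all large $W$, uniformly in $n\ge3$ and $|E|\le C_0$,
\begin{equation}\label{eq:fm}
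\E\|G_{ab}(E)\|^{1/2}\le W^{11}\exp\Big(-\frac{|a-b|}{W^\e\xi(E)}\Big)\qquad\text{for all }a,b.
\end{equation}
Moreover, for all $x,y$,
\begin{equation}\label{eq:corr}
\E\sum_{k:|\lambda_k|\le C_0}|u_k(x)u_k(y)|\exp\Big(\frac{|x-y|}{W^{1+\e}\xi(\lambda_k)}\Big)\le W^8.
\end{equation}
\end{theorem}

For a unit vector $u$, let $\rad_D(u)$ be the least radius of a ball in $\Z_L^d$ outside of which $\sum_y|u(y)|^2\le N^{-D}$. For $d=1$ set
\[
\mathsf L_k:=\min\big\{N,\ W^2(2-|\lambda_k|)_++W^{6/5}\big\}.
\]

\begin{theorem}[Mobility edges for $d=1$]\label{thm:1d}
Let $d=1$ and $W\ge L^\delta$ for a constant $\delta>0$. For any fixed $\e,D>0$, w.h.p., every $k$ satisfies
\[
\rad_D(u_k)\le N^\e\,\mathsf L_k\qquad\text{and}\qquad N^{-\e}\le\mathsf L_k\|u_k\|_\infty^2\le N^\e.
\]
\end{theorem}

The last inequality is due to \cite{YY}. Let $W=N^\alpha$ with $1/2<\alpha<5/6$. Then all eigenvectors with $|\lambda_k|\ge2-N^{-c_{1,\alpha}-\e}$ are localized on $N^{1-c}$ sites, while those with $|\lambda_k|\le2-N^{-c_{1,\alpha}+\e}$ are delocalized.

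Write $\wh k=\min\{k,N+1-k\}$.

\begin{theorem}[Mobility edges for $d=2$]\label{thm:2d}
Let $d=2$, $W\ge L^\delta$ and $N\ge W^{3+\e}$ for constants $\delta,\e>0$. There is a deterministic $E_c$ with $|E_c-2|\le W^{-2+\e}$ such that, for any fixed $\tau,D>0$, the following hold w.h.p.
\begin{enumerate}
\item[(a)] If $|\lambda_k|\ge E_c$, then $\rad_D(u_k)\le W^{3/2+\e}$.
\item[(b)] If $\wh k\le NW^{-3-\e}$, then $|\lambda_k|\ge E_c$.
\item[(c)] If $\wh k\ge NW^{-3+\e}$, then $\|u_k\|_\infty^2\le N^{-1+\tau}$.
\end{enumerate}
\end{theorem}

Part (c) is the delocalization theorem of \cite{YY}, combined with a count of the edge eigenvalues. The exponent $3/2$ in (a) is optimal by Theorem \ref{thm:YY}(iv) below. Together, Theorems \ref{thm:1d} and \ref{thm:2d} show that the exponent $1-d/6$ in the condition of \cite{YY} for complete delocalization is sharp in both dimensions.

Two points remain open. We do not remove the factors $W^\e$, so in the bulk \eqref{eq:fm} is slightly weaker than the bound of \cite{D1} for real matrices. Also, for $d=2$ we do not decide the nature of the states with $2-W^{-2+\e}<|\lambda_k|<E_c$. This window may contain the energies $\pm2$ themselves, where \cite{YY} predicts localization.

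\begin{proof}[\bf Proof of Theorem \ref{thm:1d}]
We have $\|H\|\le C_0$ w.h.p.\ for a suitable constant $C_0$. By Markov's inequality, with probability at least $1-N^{-D'}$ the sums in \eqref{eq:corr} are at most $N^{D'+10}$ for all $x,y$. Choose $x_k$ with $|u_k(x_k)|\ge N^{-1/2}$. Then
\[
|u_k(y)|\le N^{D'+11}\exp\big(-|y-x_k|/(W^{1+\e}\xi(\lambda_k))\big).
\]
Since $W\xi(E)\le W^2(2-|E|)_++W^{6/5}$ and $\rad_D\le N$, we get $\rad_D(u_k)\le N^{2\e}\mathsf L_k$. This forces $\|u_k\|_\infty^2\ge cN^{-2\e}/\mathsf L_k$. Here $\e$ and $D'$ are arbitrary. The upper bound on $\|u_k\|_\infty$ is Theorem \ref{thm:YY}(iv).
\end{proof}

\section{Main tools}\label{sec:tools}

\subsection{Local laws}

Let $m$ be the Stieltjes transform of the semicircle law. For $z=E+\ii\eta$ with $|E|\le C_0$ and $0<\eta\le1$,
\begin{equation}\label{eq:imm}
\im m(z)\asymp\sqrt{\kappa_E+\eta}\quad(|E|\le2),\qquad \im m(z)\asymp\frac{\eta}{\sqrt{\kappa_E+\eta}}\quad(|E|\ge2).
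\end{equation}
Define
\[
\ell(z):=\min\big\{n,\sqrt{\im m(z)/\eta}\big\},\qquad g(z):=W^d\ell(z)^d\,\eta\im m(z).
\]
We call such a $z$ \emph{admissible} if $g(z)\ge W^c$ for a fixed $c>0$. The next theorem contains everything that we use from \cite{YY}.

\begin{theorem}[Yang--Yin \cite{YY}]\label{thm:YY}
Let $W\ge L^\delta$, let $z$ be admissible, and fix $\tau,c>0$. The following hold w.h.p.
\begin{enumerate}
\item[(i)] $\max_x|G_{xx}(z)-m(z)|\le\frac12\im m(z)$.
\item[(ii)] $G_{ab}(z)$ is negligible for $|a-b|\ge W^\tau\ell(z)$.
\item[(iii)] If $d=2$ and $W\ge L^{2/3+c}$, then $\|H\|\le2+N^{-2/3+\tau}$.
\item[(iv)] For $d=1$, $\|u_k\|_\infty^2\le N^\tau/\mathsf L_k$ for all $k$. For $d=2$, $\|u_k\|_\infty^2\le N^\tau(N^{-1}+W^{-3})$ for all $k$, and $\|u_k\|^2_\infty\le N^{-1+\tau}$ if $|\lambda_k|\le2-N^{-2/3}-W^{-2+c}$.
\end{enumerate}
\end{theorem}

By \eqref{eq:imm}, the condition $g(z)\ge W^c$ places $z$ in the domain $\mathbf D_{C_0,\mathfrak d}(\mathfrak c)$ of \cite{YY} with $\mathfrak d=\mathfrak c=c/10$. Part (i) is Theorem 2.4 there, whose entrywise error equals $W^\tau g(z)^{-1/2}\im m(z)$. Part (ii) is the decay estimate of Theorem 5.2 together with the propagator bound of Lemma 3.13. Parts (iii) and (iv) follow from Theorem 2.3 and Corollary 2.9.

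We also use that the norms $\|H_{ab}\|$ have bounded moments and are bounded w.h.p. In particular, $\|H\|\le C$ w.h.p.\ when $W\ge L^\delta$.

\begin{lemma}[Locality]\label{lem:local}
Let $W\ge L^\delta$, let $z$ be admissible, and fix $p\ge1$ and $\tau>0$. If $\dist(a,\Lambda^c)\ge W^\tau\ell(z)$, then $P_aG(z)^pP_{\Lambda^c}$ and $P_a(G(z)^p-G^\Lambda(z)^p)$ are negligible.
\end{lemma}

\begin{proof}
All resolvents have norm at most $1/\eta\le N$. In each term of the block expansion of $P_aG^pP_{\Lambda^c}$, one factor is negligible by Theorem \ref{thm:YY}(ii). The second claim follows from the first, from the identity
\begin{equation}\label{eq:geo}
G-G^\Lambda=GP_{\Lambda^c}(1-HG^\Lambda),
\end{equation}
and from $G^p-(G^\Lambda)^p=\sum_{j<p}G^j(G-G^\Lambda)(G^\Lambda)^{p-1-j}$.
\end{proof}

\subsection{A priori bounds and integration by parts}

Let $X$ be a deterministic Hermitian $N'\times N'$ matrix plus a diagonal of independent $\cN(0,s_0W^{-d})$ variables. The Wegner estimate and the fractional moment bound \cite{We,AM,AW} state that
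\begin{equation}\label{eq:wegner}
\P(\|X^{-1}\|\ge t)\le CW^{d/2}N'/t,\qquad \E|(X^{-1})_{xy}|^s\le C_sW^{ds/2}\quad(0<s<1).
\end{equation}
The second bound only requires averaging over $X_{xx}$ and $X_{yy}$. For $d=1$, summing over entries gives, for fixed $s<1$,
\begin{equation}\label{eq:apriori}
\E\big[\|G^\Lambda_{ab}(E)\|^s\,\big|\,\text{all blocks of $H$ except }H_{aa},H_{bb}\big]\le W^3.
\end{equation}

Next, let $A$ be a centered Gaussian vector in a real space $\mathcal E$ of Hermitian matrices, with covariance $\Sigma\ge cW^{-d}$ for the Hilbert--Schmidt inner product. Let $V:\mathcal E\to\mathcal E$ be $C^1$ and bounded, with bounded derivative $\nabla V$. Put $\partial^*V=\langle\Sigma^{-1}A,V\rangle-\operatorname{div}V$. Integrating by parts once, and then twice, gives
\begin{equation}\label{eq:ibp}
\E\,\partial_V\phi=\E[\phi\,\partial^*V],\qquad
\E(\partial^*V)^2=\E\langle V,\Sigma^{-1}V\rangle+\E\tr(\nabla V)^2\le CW^d\,\E\|V\|_2^2+\E\|\nabla V\|_2^2.
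\end{equation}
Here $\phi$ is bounded and locally Lipschitz near the support of $V$, and its directional derivative $\partial_V\phi$ is bounded. To estimate $\|\nabla V\|_2$, we use that the map $X\mapsto B_1XB_2$ on Hermitian matrices has Hilbert--Schmidt norm $\|B_1\|_2\|B_2\|_2$.

\section{Chains with few channels}\label{sec:chain}

In this section $d=1$, and constants depend only on $s_0,s_1$. A \emph{cell} is a random matrix $M=S+A$ on $\C^W_-\oplus\C^W_+$. Here $A$ is distributed as the restriction of $H$ to two adjacent blocks, and $S$ is any deterministic Hermitian matrix that preserves both summands. No bound on $S$ is assumed.

\begin{theorem}\label{thm:chain}
Let $1\le r\le W$ and $K\ge3$. Let $\cH$ be a Hermitian block tridiagonal matrix with independent cells $S_i+A_i$, $1\le i\le K$, on the diagonal, and deterministic blocks $T_i$ in the positions $(i,i+1)$. Suppose that each $T_i$ has rank at most $r$, vanishes on $\C^W_+$, and has range in $\C^W_+$. Then
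\[
\E\|(\cH^{-1})_{1K}\|^{1/4}\le W^2\exp\big(-cK(r\log W)^{-81}\big).
\]
\end{theorem}

We first study a single cell $M$. Let $Y^\pm$ be deterministic matrices, each having between $1$ and $r$ linearly independent columns in $\C^W_\pm$. Put
\[
Y=(Y^-,Y^+),\qquad F=Y^*M^{-1}Y=\begin{pmatrix}F^{--}&F^{-+}\\F^{+-}&F^{++}\end{pmatrix},\qquad q=(r\log W)^3.
\]
For $\eta>0$ let
\[
\cR=(M-\ii\eta)^{-1},\qquad \cN(\eta)=W\eta^2+\tr\frac{\eta^2}{M^2+\eta^2}.
\]
Fix a smooth function $\chi_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,4]$ and $0$ on $[5,\infty)$.

\subsection{The spectral scale of a cell}

\begin{lemma}\label{lem:scale}
There are a deterministic $\eta>0$ with $W\eta^2\le4q$ and an event $\Omega$ with $\P(\Omega)\ge c/\log W$ on which the following hold. First, $\cN(\eta)\le4q$ and $\eta\|M^{-1}\|\le q^3$. Second, there are invertible matrices $B^\pm$, depending on $M$, such that $\wh Y^\pm=Y^\pm B^\pm$ and $\wh Y=(\wh Y^-,\wh Y^+)$ satisfy
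\begin{equation}\label{eq:iso}
\tfrac12\le\wh Y^*(\im\cR)\wh Y\le\tfrac32,\qquad\|(\wh Y^-)^*\cR\wh Y^+\|\le\tfrac12.
\end{equation}
\end{lemma}

\begin{proof}
The law of $A$ is invariant under conjugation by $U(W)\times U(W)$, so we may assume that $S$ is diagonal.

\smallskip\noindent\textbf{Step 1} (Choice of $\eta$).
By \eqref{eq:wegner}, $\|M^{-1}\|\le W^2$ with probability $1-o(1)$, and then $\cN(W^{-3})<1$. Also $\cN(W^2)>q$, and $\cN(\eta)\le\cN(2\eta)\le4\cN(\eta)$. Hence, for one of the $O(\log W)$ numbers $\eta=2^jW^{-3}\le2W^2$, the event
\[
\Omega_0=\{q\le\cN(\eta)\le4q\}
\]
has probability at least $c/\log W$. Fix this $\eta$ and write $\cN=\cN(\eta)$. Since $\Omega_0$ is not empty, $W\eta^2\le4q$.

\smallskip\noindent\textbf{Step 2} (A Wegner estimate on the scale $\eta$).
Let $V_0=\chi_0(\cN/q)\,\eta^2\im\cR$. The spectral theorem and $\dd\cR=-\cR(\dd M)\cR$ give
\[
\|\eta^2\im\cR\|_2^2\le\eta^2\cN,\qquad\|\nabla(\eta^2\im\cR)\|_2\le\eta^2\|\cR\|_2^2\le\cN,\qquad\|\nabla\cN\|_2^2\le\cN/\eta^2.
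\]
Thus $\E|\partial^*V_0|\le Cq$ by \eqref{eq:ibp}.

Choose a smooth $\psi$ supported in $[-\eta,\eta]$ with $|\psi|\le1$ and $\psi'\ge-C/\eta$, such that $\psi'\ge cq^3/\eta$ on $[-\eta/q^3,\eta/q^3]$. At most $2\cN$ eigenvalues of $M$ lie in $[-\eta,\eta]$. Therefore $|\tr\psi(M)|\le10q$ on the support of $V_0$, and
\[
\partial_{V_0}\tr\psi(M)\ge cq^3\,\mathbf 1\big(\cN\le4q,\ \eta\|M^{-1}\|>q^3\big)-Cq.
\]
By \eqref{eq:ibp}, the left side has expectation at most $Cq^2$. Hence $\P(\Omega_0\cap\{\eta\|M^{-1}\|>q^3\})\le C/q$.

\smallskip\noindent\textbf{Step 3} (Off-diagonal entries).
Put $\sigma=Cq^{-1/2}\log W$ with $C$ large. We claim that on $\Omega_0$, outside an event of probability $O(1/W)$,
\begin{equation}\label{eq:offd}
|\cR_{xy}|^2\le16\sigma^2\im\cR_{xx}\im\cR_{yy}\qquad\text{for all }x\ne y.
\end{equation}
Let $\cR',\cN'$ be the analogues of $\cR,\cN$ for the minor of $M$ without $x,y$. By interlacing, $|\cN'-\cN|\le4$. Let $\mathbf a_x,\mathbf a_y$ be the columns $x,y$ of $A$ without their entries $x,y$. The restriction of $\cR$ to $\{x,y\}$ is the inverse of $\left(\begin{smallmatrix}\alpha_x&\beta\\\beta'&\alpha_y\end{smallmatrix}\right)$, where
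\[
\alpha_x=M_{xx}-\ii\eta-\mathbf a_x^*\cR'\mathbf a_x,\qquad\beta=A_{xy}-\mathbf a_x^*\cR'\mathbf a_y,
\]
and $\alpha_y,\beta'$ are obtained by exchanging $x$ and $y$.

Condition on a minor with $\cN'\ge q-4$. Then $\beta,\beta'$ are centered Gaussian polynomials of degree two, with variance at most
\[
C(W^{-1}+W^{-2}\|\cR'\|_2^2)=C\cN'/(W\eta)^2.
\]
So $|\beta|,|\beta'|\le C\sqrt{\cN'}\log W/(W\eta)$ with probability at least $1-W^{-3}$. Next,
\[
W\eta|\im\alpha_x|=W\eta^2+W\mathbf a_x^*(\eta\im\cR')\mathbf a_x,\qquad0\le\eta\im\cR'\le1.
\]
A Gaussian integral gives $\E\exp(-W\eta|\im\alpha_x|)\le e^{-2c\cN'}$. Hence $|\im\alpha_x|\ge c\cN'/(W\eta)$, except with probability $e^{-c\cN'}\le W^{-3}$. The same holds for $\alpha_y$.

On these events, $|\beta|,|\beta'|\le\sigma\min\{|\im\alpha_x|,|\im\alpha_y|\}$. Since $\sigma=o(1)$, inverting the $2\times2$ matrix gives
\[
|\cR_{xy}|\le\frac{2|\beta|}{|\alpha_x\alpha_y|},\qquad\im\cR_{xx}\ge\frac{|\im\alpha_x|}{2|\alpha_x|^2},\qquad\im\cR_{yy}\ge\frac{|\im\alpha_y|}{2|\alpha_y|^2}.
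\]
A union bound over $x,y$ proves the claim.

\smallskip\noindent\textbf{Step 4} (Averaging over phases).
Let $\Omega_1\subset\Omega_0$ be the event on which $\eta\|M^{-1}\|\le q^3$ and \eqref{eq:offd} hold. As $q\ge(\log W)^3$, we have $\P(\Omega_1)\ge c/\log W$. Let $\cR_0$ be the diagonal part of $\cR$, and take
\[
B^\pm=\big((Y^\pm)^*(\im\cR_0)Y^\pm\big)^{-1/2}.
\]
Since $Y^-$ and $Y^+$ have disjoint supports, $\wh Y^*(\im\cR_0)\wh Y=1$ and $(\wh Y^-)^*\cR_0\wh Y^+=0$.

Conjugating $M$ by a diagonal unitary matrix preserves its law, the event $\Omega_1$, and the matrices $\cR_0$ and $\wh Y$. Averaging over these conjugations yields
\[
\E\,\mathbf 1_{\Omega_1}\|\wh Y^*(\cR-\cR_0)\wh Y\|_2^2
=\E\,\mathbf 1_{\Omega_1}\sum_{i,j}\sum_{x\ne y}|\wh Y_{xi}|^2|\cR_{xy}|^2|\wh Y_{yj}|^2\le64r^2\sigma^2\,\P(\Omega_1).
\]
Because $r\sigma=o(1)$, the event $\Omega=\Omega_1\cap\{\|\wh Y^*(\cR-\cR_0)\wh Y\|\le\frac12\}$ has probability at least $\P(\Omega_1)/2$. On it, \eqref{eq:iso} holds.
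\end{proof}

\subsection{Dilating the transmission}

\begin{lemma}\label{lem:dilate}
Let $\nu_t$ be the law of $(e^tF^{-+},F^{++})$, and let $h=q^{-13}$. Then the common part $\nu_0\wedge\nu_h$ has total mass at least $1/q$.
\end{lemma}

\begin{proof}
Put $\Phi=M^{-1}Y$, and let $\Phi^\dagger=(\Phi^*\Phi)^{-1}\Phi^*$ be its left inverse. Let $\pi_\pm$ be the coordinate projections onto the two groups of column indices. Define
\[
\Pi_\pm=\Phi\pi_\pm\Phi^\dagger,\qquad\Delta=\pi_-F\pi_++\pi_+F\pi_-,\qquad V=-(\Phi^\dagger)^*\Delta\Phi^\dagger.
\]
Then $\partial_VF=-\Phi^*V\Phi=\Delta$. In particular,
\begin{equation}\label{eq:flow}
\partial_VF^{-+}=F^{-+},\qquad\partial_VF^{++}=0.
\end{equation}
With $\eta$ and $\Omega$ from Lemma \ref{lem:scale}, set
\[
\Theta=\|\Pi_-\|_2^2+\|\Pi_+\|_2^2+\eta^{-2}\|V\|_2^2+\eta^2\|M^{-1}\|_2^2,\qquad\chi=\chi_0(\Theta/q^8).
\]

We first show that $\chi=1$ on $\Omega$. The matrices $\Pi_\pm$ and $V$ do not change when $Y$ is replaced by $\wh Y$, so we compute them with $\wh Y$. On $\Omega$,
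\[
\eta^{-1}\im\cR\le M^{-2}\le(1+q^6)\eta^{-1}\im\cR.
\]
Hence \eqref{eq:iso} gives $\|\Phi^\dagger\|^2\le2\eta$ and $\|\Phi\|^2\le3q^6/\eta$. The identity
\[
M^{-1}-\cR=(\im\cR)^{1/2}(\eta M^{-1}-\ii)(\im\cR)^{1/2}
\]
and \eqref{eq:iso} give $\|\Delta\|\le Cq^3$. Therefore $\|\Pi_\pm\|\le Cq^3$ and $\|V\|\le Cq^3\eta$. These matrices have rank at most $2r$, and $\eta^2\|M^{-1}\|_2^2\le(1+q^6)\cN\le8q^7$. So $\Theta\le q^8$ on $\Omega$, and $\E\chi\ge c/\log W$.

Next we bound the derivative of $\chi V$. This field is smooth and vanishes near the singular matrices. Let $\Pi=\Pi_-+\Pi_+$, the orthogonal projection onto the range of $\Phi$. Differentiating in a Hermitian direction $X$, we find $\dd\Phi=-M^{-1}X\Phi$ and $\dd\Phi^\dagger=\Phi^\dagger Z$, where
\[
Z=M^{-1}X\Pi-\Pi XM^{-1}(1-\Pi).
\]
Consequently,
\[
\dd\Pi_\pm=-M^{-1}X\Pi_\pm+\Pi_\pm Z,\qquad
\dd V=Z^*V+VZ+\Pi_-^*X\Pi_++\Pi_+^*X\Pi_-.
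\]
On the support of $\chi$, the norms $\|\Pi_\pm\|_2$, $\eta^{-1}\|V\|_2$ and $\eta\|M^{-1}\|_2$ are at most $Cq^4$. The map $X\mapsto Z$ thus has Hilbert--Schmidt norm at most $Cq^8/\eta$, and
\[
\eta\|\nabla\Pi_\pm\|_2+\|\nabla V\|_2+\eta^2\|\nabla M^{-1}\|_2\le Cq^{12},\qquad\|\nabla\chi\|_2\le Cq^8/\eta.
\]
It follows that $\|\nabla(\chi V)\|_2\le Cq^{12}$. Also $W\|\chi V\|_2^2\le Cq^8W\eta^2\le Cq^9$. By \eqref{eq:ibp}, $\E|\partial^*(\chi V)|\le Cq^{12}$.

Finally, let $\phi\in C_c^1$ with $|\phi|\le1$, and put $\phi_t=\phi(e^tF^{-+},F^{++})$. By \eqref{eq:flow}, $\partial_t\phi_t=\partial_V\phi_t$. Hence
\[
|\partial_t\E[\chi\phi_t]|=|\E[\phi_t\,\partial^*(\chi V)]|\le Cq^{12}.
\]
Let $\nu_t^\chi\le\nu_t$ be the image of the measure $\chi\,\dd\P$ under $(e^tF^{-+},F^{++})$. We have shown that $\nu_0^\chi$ and $\nu_h^\chi$ differ by at most $C/q$ in total variation. Their common part has mass at least $c/\log W-C/q\ge1/q$.
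\end{proof}

\subsection{Proof of Theorem \ref{thm:chain}}

We may assume that no $T_i$ vanishes. Write $T_i=Y_i^+(Y_{i+1}^-)^*$, with factors of full column rank whose columns lie in $\C_+^W$ and $\C_-^W$ respectively. Put $F_i^{\pm+}=(Y_i^\pm)^*M_i^{-1}Y_i^+$, where the $M_i$ are the successive Schur complements
\[
M_1=S_1+A_1,\qquad M_{i+1}=S_{i+1}-Y_{i+1}^-F_i^{++}(Y_{i+1}^-)^*+A_{i+1}.
\]
Then
\begin{equation}\label{eq:prod}
(\cH^{-1})_{1K}=(-1)^{K-1}M_1^{-1}Y_1^+\,F_2^{-+}\cdots F_{K-1}^{-+}\,(Y_K^-)^*M_K^{-1}.
\end{equation}
Given $A_1,\dots,A_{i-1}$, the matrix $M_i$ is a cell, and its law depends only on $F_{i-1}^{++}$.

Apply Lemma \ref{lem:dilate} to the conditional law $\nu_0$ of $(F_i^{-+},F_i^{++})$, for $2\le i\le K-1$. Let $\mu$ be $\nu_0\wedge\nu_h$ normalized to mass one. Let $\mu'$ be the image of $\mu$ when the first coordinate is multiplied by $e^{-h}$. Both $\mu/q$ and $\mu'/q$ are dominated by $\nu_0$, so
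\[
\nu_0=\frac1q\cdot\frac{\mu+\mu'}2+\Big(1-\frac1q\Big)\mu''
\]
for a probability measure $\mu''$. These measures depend measurably on $F_{i-1}^{++}$.

We can therefore sample \eqref{eq:prod} as follows. Let $\mathcal I$ contain each index $2\le i\le K-1$ independently with probability $1/q$. For $i\notin\mathcal I$, draw the pair from $\mu''$. For $i\in\mathcal I$, draw it from $\mu$ and multiply its first coordinate by $e^{-h\omega_i}$, where $\omega_i\in\{0,1\}$ is an independent fair bit. The bits affect no $F_i^{++}$, and hence no later step. Thus $\|(\cH^{-1})_{1K}\|$ has the law of
\[
U=U_0\exp\Big(-h\sum_{i\in\mathcal I}\omega_i\Big),
\]
where the bits are independent of $(U_0,\mathcal I)$. Since $\cosh(h/8)\le e^{-ch^2}\sqrt{\cosh(h/4)}$,
\[
\E[U^{1/4}\mid U_0,\mathcal I]\le e^{-ch^2|\mathcal I|}\,\E[U^{1/2}\mid U_0,\mathcal I]^{1/2}.
\]
By \eqref{eq:wegner}, $\E U^{1/2}\le W^3$. The Cauchy--Schwarz inequality now gives
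\[
\E U^{1/4}\le W^{3/2}\big(\E e^{-2ch^2|\mathcal I|}\big)^{1/2}\le W^{3/2}e^{-c'Kh^2/q}.
\]
As $h^2/q=(r\log W)^{-81}$, the theorem follows. \qed

\section{Localization in dimension one}\label{sec:1d}

Fix $|E|\le C_0$ and write $\xi=\xi(E)$. We may assume $\e<1$, and we put $\theta=\e/600$.

\subsection{Counting channels}

\begin{lemma}\label{lem:rank}
Let $l=\lceil W^{2\theta}\xi\rceil$, and let $I=[-l,l]$ be an open chain of blocks. Then $G^I_{-l,l}(E)$ is the sum of a matrix of rank at most $W^{7\theta}$ and a negligible matrix.
\end{lemma}

\begin{proof}
Join the ends of $I$ by an independent hopping block. This gives a matrix $\wt H$ as in Definition \ref{def:model}, with $n=2l+1$ and $L\le W^3$. Denote its resolvent by $\wt G$. With $\bar\kappa=\kappa_E+W^{-4/5}$, define the Thouless energy
\[
\eta_0=\begin{cases}W^{-2}\bar\kappa^{-3/2},&|E|\le2,\\W^{-1/2}\bar\kappa^{3/8},&|E|>2,\end{cases}
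\qquad\text{and put}\quad\rho=\im m(E+\ii\eta_0).
\]
In both cases $\kappa_E+\eta_0\asymp\bar\kappa$, and \eqref{eq:imm} gives $\rho/\eta_0\asymp\xi^2$ and $W\xi\eta_0\rho\asymp1$. For $1\le t\le W^{2\theta}$, the point $z_t=E+\ii t\eta_0$ therefore satisfies
\[
c\rho\le\im m(z_t)\le t\rho,\qquad ct^{-1/2}\xi\le\ell(z_t)\le C\xi,\qquad g(z_t)\ge ct^{1/2}.
\]

Take $t=W^{2\theta}$ in Theorem \ref{thm:YY}(i). W.h.p., the number of eigenvalues of $\wt H$ within $t\eta_0$ of $E$ is at most
\[
2t\eta_0\im\tr\wt G(z_t)\le Ct^2Wl\eta_0\rho\le W^{7\theta}.
\]
Now let $z=E+\ii W^\theta\eta_0$ and $J=(E-z)\wt G(z)$. By the spectral theorem, $J^p$ is within $W^{-p\theta}$ of a matrix of rank at most $W^{7\theta}$.

Let $\Psi=G^I(E)P_l$. Since $1-J=\wt G(z)(\wt H-E)$,
\[
G^I_{0,l}(E)=P_0\Psi=P_0J^p\Psi+\sum_{j=0}^{p-1}P_0J^j\wt G(z)(\wt H-E)\Psi.
\]
The range of $(\wt H-E)\Psi$ is supported on the blocks $\pm l$. By Lemma \ref{lem:local}, the sum is bounded by a negligible quantity times $1+\|G^I(E)\|$. Finally,
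\[
G^I_{-l,l}(E)=-G^{[-l,-1]}_{-l,-1}(E)\,H_{-1,0}\,G^I_{0,l}(E).
\]
By \eqref{eq:wegner}, the two resolvents at the real energy $E$ have norm at most $W^{D+5}$ outside an event of probability $W^{-D}$. Choosing $p$ large in terms of $D$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:loc}}

For the open chain $[1,j]$, put $\mathsf f(j)=\E\|G^{[1,j]}_{1j}(E)\|^{1/2}$.

\smallskip\noindent\textbf{Step 1} (Initial scale).
Let $K=\lceil W^{570\theta}\rceil$. Consider a chain made of $K$ pairs of adjacent blocks, with consecutive pairs separated by segments of $2l+1$ blocks. Its length $j_0$ is at most $W^{\e}\xi$.

Condition on all entries except those inside the pairs. Let $\cH$ be the Schur complement of $H^{[1,j_0]}-E$ onto the pairs. The two blocks of a pair are attached to different segments, so the diagonal blocks of $\cH$ are independent cells. Each link $T_i$ is a corner block of the resolvent of a segment, multiplied on either side by a hopping block. Replace each $T_i$ by its best approximation of rank at most $r=\lfloor W^{7\theta}\rfloor$, and call the result $\cH'$.

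By Lemma \ref{lem:rank}, $\cH-\cH'$ is negligible. The Wegner bound \eqref{eq:wegner} applies to both matrices, so $\cH^{-1}-\cH'^{-1}$ is negligible too. Since $K(r\log W)^{-81}\ge W^\theta$, Theorem \ref{thm:chain} shows that $(\cH'^{-1})_{1K}$ is negligible. Hence so is $G^{[1,j_0]}_{1j_0}(E)$, which is a submatrix of $(\cH^{-1})_{1K}$. H\"older's inequality and \eqref{eq:apriori} with $s=3/4$ give $\mathsf f(j_0)\le W^{-5}$.

\smallskip\noindent\textbf{Step 2} (Exponential decay).
We use a one-dimensional version of the finite-volume criterion of \cite{ASFH}. For $1<a<j$,
\[
G^{[1,j]}_{1j}=G^{[1,a-1]}_{1,a-1}\,H_{a-1,a}\,G^{[1,j]}_{aa}\,H_{a,a+1}\,G^{[a+1,j]}_{a+1,j}.
\]
Only the middle factor depends on $H_{aa}$, and the other four factors are independent. So \eqref{eq:apriori} yields $\mathsf f(i+j+1)\le CW^3\mathsf f(i)\mathsf f(j)$. Thus $\mathsf f(j+j_0+1)\le\mathsf f(j)/W$. As $\mathsf f\le W^3$, we obtain
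\[
\mathsf f(j)\le W^4e^{-j/j_0}\qquad\text{for all }j\ge1.
\]

On the torus, \eqref{eq:fm} follows from \eqref{eq:apriori} if $|a-b|\le1$. Otherwise, removing $a$ and $b$ leaves two arcs $I_1,I_2$, each with at least $|a-b|-1$ blocks, and
\[
G_{ab}=G^{\{b\}^c}_{aa}\,\big(H(G^{I_1}+G^{I_2})H\big)_{ab}\,G_{bb}.
\]
Average first over $H_{bb}$ and then over $H_{aa}$, using \eqref{eq:apriori} each time. This gives $\E\|G_{ab}\|^{1/2}\le CW^{10}e^{-|a-b|/j_0}$, which proves \eqref{eq:fm}.

\smallskip\noindent\textbf{Step 3} (Eigenvectors).
We use the standard rank-one argument \cite{AW}. The rational function $\varphi(E)=G_{yx}(E)/G_{xx}(E)$ does not depend on $H_{xx}$, and $\varphi(\lambda_k)=u_k(y)/u_k(x)$ whenever $u_k(x)\ne0$. Integrating $\sum_k|u_k(x)|^2\delta_{\lambda_k}$ over $H_{xx}$ with respect to Lebesgue measure gives Lebesgue measure. Hence, for any function $w\ge0$,
\[
\E\sum_k|u_k(x)|^{7/4}|u_k(y)|^{1/4}w(\lambda_k)\le CW^{1/2}\int w(E)\,\E|\varphi(E)|^{1/4}\,\dd E.
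\]
Schur's formula for $1/G_{xx}$ and \eqref{eq:wegner} give $\E|G_{xx}(E)|^{-1/2}\le W^2$. Let $a,b$ be the blocks containing $x,y$. By the Cauchy--Schwarz inequality and \eqref{eq:fm} with $\e/2$,
\[
\E|\varphi(E)|^{1/4}\le W^{13/2}\exp\big(-|a-b|/(2W^{\e/2}\xi(E))\big).
\]
Take for $w$ the exponential weight in \eqref{eq:corr}, restricted to $[-C_0,C_0]$. Since $|x-y|\le W(|a-b|+1)$, the resulting bound is $CW^7$. The same holds with $x$ and $y$ exchanged. The inequality $2st\le s^{7/4}t^{1/4}+s^{1/4}t^{7/4}$ now proves \eqref{eq:corr}. \qed

\section{Localization in dimension two}\label{sec:2d}

We work under the assumptions of Theorem \ref{thm:2d}, and may take $\e<1$. Since $H$ and $-H$ have the same law, it suffices to treat the upper edge. Set
\[
\theta=\e/30,\qquad\eta=W^{-2+\theta},\qquad\ell_0=W^{1/2},\qquad R=\lceil W^{6\theta}\ell_0\rceil,\qquad\gamma=W^{-11\theta}.
\]
Then $n\ge W^{15\theta}\ell_0$. For $z=E+\ii\eta'$ with $2\le E\le C_0$, $0<\eta'\le1$ and $\kappa_E+\eta'\ge\eta$, \eqref{eq:imm} gives
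\begin{equation}\label{eq:2dscales}
\ell(z)\le CW^{-\theta/4}\ell_0,\qquad g(z)\asymp W^2\eta'^2/(\kappa_E+\eta').
\end{equation}

\subsection{The resolvent above the spectrum}

\begin{lemma}\label{lem:norm}
W.h.p., $\|H\|\le2+\eta$.
\end{lemma}

\begin{proof}
Take an odd $n'\asymp W^{-\theta/8}\ell_0$, and let $Q_a$ be the square of side $n'-2$ centered at the block $a$. Then $H^{Q_a}$ has the law of a principal submatrix of the model with $n'$ blocks per side. That model has dimension $N'\asymp W^{3-\theta/4}$, so Theorem \ref{thm:YY}(iii) applies to it. Hence $\|H^{Q_a}\|\le2+\eta/2$ for all $a$, w.h.p.

Suppose that $Hu=\lambda u$ with $\|u\|=1$ and $2+\eta<\lambda\le C_0$. Choose $E\in[2+\eta,C_0]$ from a fixed grid of mesh $W^{-3}$ with $|E-\lambda|\le W^{-3}$, and let $z=E+\ii W^{-\theta/4}\kappa_E$. By \eqref{eq:2dscales}, $z$ is admissible and Lemma \ref{lem:local} applies with $\Lambda=Q_a$. Since $u=(\lambda-z)^pG(z)^pu$ and $\|G^{Q_a}(z)\|\le2/\kappa_E$, we get
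\[
\|u_a\|\le(4W^{-\theta/4})^p+N^{-1}\qquad\text{for every }a.
\]
For large $p$ this contradicts $\|u\|=1$.
\end{proof}

Let $f$ be smooth and compactly supported, with $|f|\le C$, $|f'|\le C/\eta$, and
\[
f(x)=\frac{\eta}{E_0-x}\quad\text{on }[-3,2+\tfrac32\eta],\qquad E_0:=2+2\eta.
\]
Put $\cF=f(H)$. By Lemma \ref{lem:norm}, w.h.p.\ $\cF=-\eta G(E_0)$ and $0\le\cF\le1$.

\begin{lemma}\label{lem:F}
The block $\cF_{ab}$ is negligible if $|a-b|\ge\ell_0$, and $P_a(\cF-f(H^\Lambda))$ is negligible if $\dist(a,\Lambda^c)\ge\ell_0$. Moreover, w.h.p., for all $a$,
\begin{equation}\label{eq:Fbounds}
\tr(\cF^2)_{aa}\le\nu:=CW^{3\theta/2}\ell_0^{-2},\qquad\sum_b\|\cF_{ab}\|\frac{|a-b|^2}{R^2}\le CW^{-\theta/4}\gamma.
\end{equation}
\end{lemma}

\begin{proof}
The point $z=E_0+\ii W^{-\theta/4}\eta$ is admissible. In the series $G(E_0)=\sum_{j\ge0}(E_0-z)^jG(z)^{j+1}$, the $j$-th term has norm at most $W^{-j\theta/4}/\eta$. Truncating the series and applying Lemma \ref{lem:local} proves the first claim. The second follows from \eqref{eq:geo} at the energy $E_0$, since $\|H^\Lambda\|\le\|H\|$.

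Next, $\cF^2\le C\eta\im G(2+\ii\eta)$. So Theorem \ref{thm:YY}(i) gives $\tr(\cF^2)_{aa}\le CW^2\eta^{3/2}$, which is the first bound in \eqref{eq:Fbounds}. By the Cauchy--Schwarz inequality, $\sum_{b:|a-b|<\ell_0}\|\cF_{ab}\|\le C\ell_0\sqrt\nu\le CW^{3\theta/4}$. This gives the second bound, as $(\ell_0/R)^2\le W^{-\theta}\gamma$.
\end{proof}

\subsection{The top eigenvalue of a square}

For a square $Q$ of $R\times R$ blocks, let $\lambda_Q$ be the largest eigenvalue of $H^Q$.

\begin{lemma}\label{lem:top}
W.h.p., $2-C\eta\le\lambda_Q\le2+\eta$. Moreover, $\P(\lambda_Q\in J)\le CW^{-2\theta}$ for every interval $J$ of length $\gamma\eta$.
\end{lemma}

\begin{proof}
The upper bound on $\lambda_Q$ follows from Lemma \ref{lem:norm}. Let $x$ lie in a central block of $Q$. For fixed $t\ge1$, Theorem \ref{thm:YY}(i) and Lemma \ref{lem:local} give, w.h.p.,
\[
\Big[\big((H^Q-2)^2+t^2\eta^2\big)^{-1}\Big]_{xx}=\frac{\im G^Q_{xx}(2+\ii t\eta)}{t\eta}\asymp(t\eta)^{-1/2},
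\]
with constants independent of $t$. If $\lambda_Q\le2-t\eta$, the left side is at least half of its value at $t=1$. This is impossible when $t$ is a large constant.

For the second claim, we apply \eqref{eq:ibp} to the diagonal blocks $(H_{aa})_{a\in Q}$, with
\[
V=\eta\ell_0^2\sum_{a\in Q}(\cF^2)_{aa}\ge0.
\]
Let $v$ be the top unit eigenvector of $H^Q$, so that $\partial_V\lambda_Q=\langle v,Vv\rangle\ge0$. The inner product $\langle\cF v_a,\cF v_b\rangle$ is negligible for $|a-b|\ge2\ell_0$. For the other pairs we bound it by $\frac12(\|\cF v_a\|^2+\|\cF v_b\|^2)$. Together with Jensen's inequality, this gives, w.h.p.,
\[
c\le f(\lambda_Q)^2\le\langle v,\cF^2v\rangle\le C\ell_0^2\sum_a\|\cF v_a\|^2+o(1).
\]
Thus $\partial_V\lambda_Q\ge c\eta$ w.h.p.

By \eqref{eq:Fbounds}, $W^2\|V\|_2^2\le W^2\eta^2\ell_0^4R^2\nu^2\le1$ w.h.p. When $\|H\|\le2+\eta$, the derivative of $V$ in a block diagonal direction $X$ is
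\[
\ell_0^2\sum_{a\in Q}(\cF X\cF^2+\cF^2X\cF)_{aa}.
\]
Since $\|(\cF^2)_{ba}\|_2\le\|P_b\cF\|_2\|\cF P_a\|_2\le\nu$, we get, w.h.p.,
\[
\|\nabla V\|_2^2\le4\ell_0^4\sum_{a,b\in Q}\|\cF_{ab}\|_2^2\|(\cF^2)_{ba}\|_2^2\le4\ell_0^4R^2\nu^3\le W^{17\theta}.
\]
On the exceptional event, $V$ and $\nabla V$ are bounded by a fixed power of $W$. Hence $\E|\partial^*V|\le W^{9\theta}$.

Now take $\phi=|J\cap(-\infty,\lambda_Q]|$ in \eqref{eq:ibp}. As $0\le\phi\le\gamma\eta$, we find
\[
c\eta\big(\P(\lambda_Q\in J)-W^{-1}\big)\le\E\,\partial_V\phi\le\gamma\eta W^{9\theta}=\eta W^{-2\theta}.\qedhere
\]
\end{proof}

The law of $\lambda_Q$ has no atoms, by \eqref{eq:wegner}. Choose $E_1$ with $\P(\lambda_Q>E_1)=W^{-\theta}$, and put $E_c=E_1+\gamma\eta$. Lemma \ref{lem:top} implies
\begin{equation}\label{eq:Ec}
\P(\lambda_Q>E_c)\ge\tfrac12W^{-\theta},\qquad2-C\eta\le E_1<E_c\le2+\eta,\qquad f(E_c)-f(E_1)\ge c\gamma.
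\end{equation}
In particular, $|E_c-2|\le W^{-2+\e}$.

\subsection{Proof of Theorem \ref{thm:2d}}

\noindent\textbf{Step 1} (Parts (b) and (c)).
The torus contains $\lfloor n/(R+1)\rfloor^2$ disjoint, pairwise non-adjacent squares of side $R$. The restriction of $H$ to their union is a direct sum of independent matrices. By interlacing, the number of eigenvalues of $H$ above $E_c$ is at least the number of these squares with $\lambda_Q>E_c$. By \eqref{eq:Ec}, this binomial variable has mean at least $cNW^{-3-13\theta}\ge W^{\e/2}$. W.h.p.\ it exceeds half its mean, which proves (b).

By Lemma \ref{lem:norm} and \eqref{eq:Fbounds}, the number of eigenvalues above $2-2\eta$ is at most $16\tr\cF^2\le CNW^{-3+3\theta/2}$. So $\wh k\ge NW^{-3+\e}$ implies $|\lambda_k|\le2-2\eta$. Since $N^{-2/3}\le\eta$, Theorem \ref{thm:YY}(iv) proves (c).

\smallskip\noindent\textbf{Step 2} (A spectral gap away from rare squares).
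Cover the torus by squares $Q_j$ of side $R$, centered on a grid with spacings between $R/20$ and $R/10$. Each block lies in a bounded number of them. Choose real $C/R$-Lipschitz functions $\zeta_j$ on $\Z_n^d$ with $\sum_j\zeta_j^2=1$, each supported at distance at least $R/10$ from $Q_j^c$. Call $Q_j$ \emph{bad} if $\lambda_{Q_j}>E_1$, and let $\cB$ be the union of the bad squares.

The IMS localization formula reads
\[
\langle v,\cF v\rangle=\sum_j\langle\zeta_jv,\cF\zeta_jv\rangle+\frac12\sum_{a,b}\sum_j(\zeta_j(a)-\zeta_j(b))^2\langle v_a,\cF_{ab}v_b\rangle.
\]
Suppose that $v$ vanishes on $\cB$. Then only squares with $\lambda_{Q_j}\le E_1$ contribute to the first sum. By Lemma \ref{lem:F}, that sum is at most $(f(E_1)+o(\gamma))\|v\|^2$. By \eqref{eq:Fbounds} and the Schur test, the second sum is $o(\gamma)\|v\|^2$. Using \eqref{eq:Ec}, we conclude that, w.h.p.,
\begin{equation}\label{eq:gap}
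\langle v,(f(\lambda)-\cF)v\rangle\ge c\gamma\|v\|^2\qquad\text{for all }\lambda\in[E_c,2+\eta]\text{ and all $v$ vanishing on }\cB.
\end{equation}

\smallskip\noindent\textbf{Step 3} (Decay away from $\cB$).
Let $Hu=\lambda u$ with $\|u\|=1$ and $\lambda\ge E_c$. By \eqref{eq:gap}, $\cB$ is not empty. For $t\ge0$ put
\[
\mu(t)=\sum_{a:\,\dist(a,\cB)\ge t}\|u_a\|^2.
\]
Let $\zeta$ be a $2/R$-Lipschitz function that equals $0$ where $\dist(\cdot,\cB)\le t+R/2$ and $1$ where $\dist(\cdot,\cB)\ge t+R$. Since $\cF u=f(\lambda)u$,
\[
\langle\zeta u,(f(\lambda)-\cF)\zeta u\rangle=\frac12\sum_{a,b}(\zeta(a)-\zeta(b))^2\langle u_a,\cF_{ab}u_b\rangle.
\]
The terms with $|a-b|\ge\ell_0$ are negligible. In every other nonzero term, both $a$ and $b$ are at distance at least $t$ from $\cB$. So \eqref{eq:gap} and \eqref{eq:Fbounds} give $\mu(t+R)\le CW^{-\theta/4}\mu(t)$, up to a negligible error. Iterating, we find for each fixed $D'$ a constant $C'$ such that, w.h.p.,
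\begin{equation}\label{eq:outside}
\mu(C'R)\le N^{-2D'}\qquad\text{for all such eigenvectors }u.
\end{equation}

\smallskip\noindent\textbf{Step 4} (Only one cluster carries mass).
Let $\cB^+$ be the $(C'R+1)$-neighborhood of $\cB$. Suppose that a connected component of $\cB^+$ has diameter larger than $R\log W$. Then some ball of radius $2R\log W$ contains $c\log W$ disjoint bad squares. Disjoint squares are independent, so this has probability at most
\[
n^2\big(CW^{-\theta}\log^2W\big)^{c\log W}.
\]
Thus, w.h.p., all components have diameter at most $R\log W$.

Let $D'>D\ge1$. Suppose that an eigenvector $u$ as in Step 3 has $\|u_a\|,\|u_b\|\ge N^{-D}$ for two blocks with $|a-b|\ge10R\log W$. By \eqref{eq:outside}, $a$ lies in a component $\mathcal C$ of $\cB^+$. This component is contained in the square $\Lambda_a$ of side $2\lceil R\log W\rceil+1$ centered at $a$. The vector $(H-\lambda)P_{\mathcal C}u=[H,P_{\mathcal C}]u$ involves only values of $u$ at distance at least $C'R$ from $\cB$, so its norm is at most $CN^{-D'}$. Hence $H^{\Lambda_a}$ has an eigenvalue within $CN^{D-D'}$ of $\lambda$. The same is true of $H^{\Lambda_b}$.

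The squares $\Lambda_a$ and $\Lambda_b$ are disjoint, so these two matrices are independent. By \eqref{eq:wegner} and a union bound, the probability that their spectra come this close for some such pair $a,b$ is at most $CN^{5+D-D'}$. Since $D'$ is arbitrary, w.h.p.\ no such pair exists.

Taking for $a$ the block of largest mass, we get $\|u_b\|<N^{-D}$ whenever $|a-b|\ge10R\log W$. Therefore
\[
\rad_D(u)\le W(10R\log W+2)\le W^{3/2+\e}.
\]
This proves (a). \qed

\end{document}
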